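\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{P}'}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
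\newcommand{\bal}{\mathrm{b}}

\begin{document}
\title{Singularity of random Hankel and Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hankel or Toeplitz matrix of size $n$ is determined by $2n-1$ numbers. We prove that if these numbers are independent random signs, then the matrix is singular with probability at most $\exp(-c\sqrt n)$ for large $n$. The same holds for every non-constant law with finitely many complex values, and for symmetric Toeplitz matrices. The bound follows from an estimate modulo primes: the determinant vanishes modulo $p$ with probability at most $p^{-1+\eps}$, for all large primes $p\le\exp(c\sqrt n)$. The proof rests on local relations in a two-dimensional array of entropies attached to a random walk on lattices.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the zeros in the array of Hankel determinants of a random sequence with finitely many values. Modulo a prime $p$, such a zero is a visit of a random walk on the lattices in $\F_p((t^{-1}))^2$ to the cusp. We bound the probability of this visit already after $O(\log^2p)$ steps. The prime may therefore be very large in comparison with the matrix, and this yields a strong bound in characteristic zero.

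We first describe the results on random matrices. We then introduce the random walk and state the main theorem, from which they follow.

\subsection{Random Hankel and Toeplitz matrices}

Let $\xi_0,\xi_1,\dots$ be independent random elements of a field, with a common law $\mu$. The associated Hankel, Toeplitz and symmetric Toeplitz matrices are
\[
\cH_n=(\xi_{i+j-1})_{i,j=1}^n,\qquad
\cT_n=(\xi_{n+i-j})_{i,j=1}^n,\qquad
\cS_n=(\xi_{|i-j|})_{i,j=1}^n .
\]

For a matrix of $n^2$ independent Bernoulli entries, Koml\'os \cite{Kom} proved that the singularity probability tends to zero. Kahn, Koml\'os and Szemer\'edi \cite{KKS} showed that it is exponentially small, and Tikhomirov \cite{Tik} found the rate. For symmetric matrices the bound $\exp(-c\sqrt n)$ was obtained in \cite{CMMM} and an exponential bound in \cite{CJMS}. These arguments use the fresh randomness in each row. They do not apply to the matrices above, in which a row adds at most one variable to the preceding rows.

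Over a finite field $\F_q$ with $\mu$ uniform, $\cH_n$ is singular with probability exactly $1/q$, by a count of Daykin \cite{D}. Elkies \cite{E} proved that the probability tends to $1/q$ whenever the Fourier transform of $\mu$ satisfies $\|\widehat\mu\|_1<\sqrt q$. This is the closest published result that we know of. For a law with $M$ values one has $\|\widehat\mu\|_1\ge q/M$, so the condition fails as soon as $q\ge M^2$. Our application is the following.

\begin{theorem}\label{thm:zero}
Let $\mu$ be a law on $\mathbb C$ whose support is finite and has at least two points. There is $c>0$ such that for all large $n$, each of $\cH_n$, $\cT_n$ and $\cS_n$ is singular with probability at most $\exp(-c\sqrt n)$.
\end{theorem}

Two rows coincide with probability at least $e^{-Cn}$, so one expects an exponential bound. We do not prove this. Remark~\ref{rem:limit} explains where the method stops. Theorem~\ref{thm:zero} is deduced from an estimate over large prime fields, in which the exponent is almost that of the uniform law.

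\begin{definition}
A law on $\F_p$ is \emph{$(\rho,M)$-admissible} if it is supported on at most $M$ points, and two distinct points $b_0,b_1$ have mass at least $2\rho$ each.
\end{definition}

\begin{theorem}\label{thm:modp}
For every $\rho,\eps>0$ and $M\ge2$ there are $c>0$ and $p_0$ with the following property. If $p$ is a prime with $p_0\le p\le\exp(c\sqrt n)$ and $\mu$ is a $(\rho,M)$-admissible law on $\F_p$, then each of $\cH_n$, $\cT_n$ and $\cS_n$ is singular with probability at most $p^{-1+\eps}$.
\end{theorem}

\subsection{Number walls and lattices}\label{sec:lattices}

The Hankel determinants of all sizes and offsets of a sequence form, up to signs and a change of coordinates, its \emph{number wall} \cite{L}. The zeros of the wall record the rational approximations to the corresponding Laurent series (see \cite{ANL}). We use this connection in the language of lattices.

Let $K=\F_p((\pi))$ and $\cO=\F_p[[\pi]]$. Let $\deg$ be the negative of the valuation, so that $\deg\pi=-1$. Fix $t\in K$ of degree $1$ and put $A=\F_p[t]$; then $K=\F_p((t^{-1}))$. The degree of a vector in $K^2$ is the larger of the degrees of its coordinates. A \emph{lattice} is a set $\La=gA^2$ with $g\in\GL_2(K)$. Its determinant $\det\La=\det g$ is defined up to $\F_p^\times$, and its \emph{height} is
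\[
\delta(\La)=\deg\det\La-2\min_{0\ne v\in\La}\deg v .
\]
Denote
\[
a=\begin{pmatrix}\pi^{-1}&0\\0&1\end{pmatrix},\qquad
u(\Theta)=\begin{pmatrix}1&\Theta\\0&1\end{pmatrix}\quad(\Theta\in K).
\]
Given a lattice $\La_0$ and random digits $\xi_m\in\F_p$ as above, the \emph{walk} is defined by $\La_{m+1}=a\,u(\xi_m)\La_m$. Since $u(\Theta)a=a\,u(\pi\Theta)$,
\begin{equation}\label{eq:walk}
\La_{m+k}=a^k\,u\Big(\sum_{i=0}^{k-1}\xi_{m+i}\pi^i\Big)\La_m .
\end{equation}
If $t=\pi^{-1}$ and $\La_0=A^2$, then $\cH_n$ is singular exactly when $\delta(\La_{2n})\ge2$ (see Lemma~\ref{lem:dictionary}).

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For every $\rho,\eps>0$ and $M\ge2$ there are $C$ and $p_0$ with the following property. Let $p\ge p_0$ be prime, let $\mu$ be a $(\rho,M)$-admissible law on $\F_p$, and let $\delta(\La_0)\le2$. Then every $n\ge C\log^2p$ satisfies
\[
\PP\big(\delta(\La_n)\ge2\big)\le p^{-1+\eps}.
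\]
\end{theorem}

The plan of the proof is as follows.
\begin{itemize}
\item We condition the walk on moving up the cusp at its last step, and suppose that this event is too likely. To each time $m$ and depth $j$ we attach the entropies of the $j$\textsuperscript{th} $\pi$-adic digit of $\La_m$, which is an element of $\mathfrak{sl}_2(\F_p)$.
\item This array obeys local relations. The entropy of the upper triangular coordinate is carried along one family of diagonals, and that of the lower triangular coordinate along the other. Up to errors, the second is at most the first.
\item Summing the relations shows that at the final time most digits have almost full entropy.
\item The conditioning removes entropy along a whole diagonal of the first family. Each point of it sends a deficit along a diagonal of the second family. So a positive proportion of the final digits do not have almost full entropy, which is a contradiction.
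\end{itemize}

Several ingredients have precedents. Over the reals, the equidistribution of expanding self-similar measures was studied in \cite{EFS,SW,BHZ}, and the passage to a random walk is due to Simmons and Weiss \cite{SW}. Comparing isotropic and anisotropic partitions by submodularity is the idea behind the subcritical multislicing estimate of B\'enard and He \cite{BH}. That a small gain of entropy under convolution forces almost invariance is familiar from \cite{Tao,H}. Conditioning on a rare event and spreading its cost over many coordinates is a device from \cite{R}. Reduction modulo very large primes is used for random polynomials in \cite{Kon,BV} and for random matrices in \cite{CMMM}. We use none of the theorems of these papers.

\subsection{Structure of the paper}
Section~\ref{sec:tools} collects facts about lattices and entropy. Section~\ref{sec:array} establishes the local relations and proves Theorem~\ref{thm:main}. Theorems~\ref{thm:modp} and~\ref{thm:zero} are deduced in Section~\ref{sec:application}.

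\section{Lattices and entropy}\label{sec:tools}

\subsection{Heights}
Every lattice has a \emph{reduced basis} (see \cite{Len}). This is an $A$-basis $v_1,v_2$, of degrees $e_1\le e_2$, such that
\[
\deg(s_1v_1+s_2v_2)=\max\{\deg s_1+e_1,\ \deg s_2+e_2\}\qquad(s_1,s_2\in K).
\]
Then $\deg\det\La=e_1+e_2$ and $\delta(\La)=e_2-e_1$. The group $\GL_2(\cO)$ preserves degrees of vectors, and hence heights.

If $\delta(\La)\ge1$, the nonzero vectors of minimal degree form the set $\F_p^\times v_1$. In this case the \emph{direction} of $\La$ is the line in $\F_p^2$ spanned by $\pi^{e_1}v_1$ modulo $\pi$. An element of $\GL_2(\cO)$ acts on directions through its reduction modulo $\pi$.

\begin{lemma}\label{lem:step}
Every lattice satisfies $\delta(a\La)=\delta(\La)\pm1$. If $\delta(\La)\ge1$, then the sign is positive if and only if $\La$ has direction $(0:1)$. If $\delta(\La)\ge2$ and the sign is negative, then $a\La$ has direction $(1:0)$.
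\end{lemma}

\begin{proof}
The matrix $a$ raises the degree of the determinant by $1$. It preserves the degree of a vector whose first coordinate has smaller degree than its second, and raises the degree of any other nonzero vector by $1$. This gives the first two claims. In the situation of the third, $av_1$ has minimal degree in $a\La$, and its first coordinate has larger degree than its second.
\end{proof}

Since $u(\xi)$ fixes $(1:0)$, a walk whose height has begun to decrease keeps descending until the height is $0$. This is the familiar shape of the excursions along a column of a number wall (compare \cite[Section 4.1]{NSS}).

\begin{lemma}\label{lem:tail}
Let $\mu$ be $(\rho,M)$-admissible and $\delta(\La_0)\le2$. There are $C_1,c_1>0$, depending only on $\rho$, such that $\PP(\delta(\La_m)\ge r)\le C_1e^{-c_1r}$ for all $m\ge0$ and $r\ge3$.
\end{lemma}

\begin{proof}
Suppose that $\delta(\La_m)\ge r$, and let $m'<m$ be the last time at which the height is at most $2$. It then equals $2$. Between $m'$ and $m$ the walk makes $k$ ascents followed only by descents, where $k\ge r-2$ and $m-m'\le2k$. By Lemma~\ref{lem:step}, at most one value of the next digit causes an ascent from a positive height. Such an ascent therefore has conditional probability at most $1-2\rho$. The probability in question is thus at most $\sum_{k\ge r-2}2k(1-2\rho)^k$.
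\end{proof}

\subsection{Digits of a lattice}\label{sec:digits}
For positive integers with $i_1+i_3\ge i_2$, consider the group
\[
B(i_1,i_2,i_3)=\SL_2(\cO)\cap
\begin{pmatrix}1+\pi^{i_2}\cO&\pi^{i_1}\cO\\ \pi^{i_3}\cO&1+\pi^{i_2}\cO\end{pmatrix}.
\]
The group $G_j=B(j,j,j)$ is normal in $\SL_2(\cO)$, of index at most $p^{3j}$. For the triples used below,
\begin{equation}\label{eq:conj}
a^{-1}B(i_1,i_2,i_3)\,a=B(i_1+1,i_2,i_3-1).
\end{equation}

If $j>\delta(\La)$, then $\La$ has trivial stabiliser in $G_j$. Indeed, if $g\in G_j$ preserves $\La$, then $(g-1)v_1$ and $(g-1)v_2$ are vectors of $\La$ of degree at most $e_2-j<e_1$, so they vanish.

Fix a base point in every $G_j$-orbit. If $j>\delta(\La)$, then $\La$ is the image of the base point of $G_j\La$ under a unique $g\in G_j$. Write $g\equiv1+\pi^jW$ modulo $\pi^{j+1}$. We call
\[
W_j(\La)=W=\begin{pmatrix}y&x\\z&-y\end{pmatrix}\in\mathfrak{sl}_2(\F_p)
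\]
the \emph{digit of $\La$ at depth $j$}. Once $G_j\La$ is known, knowing an orbit in the first row below is the same as knowing the coordinates under it:
\[
\begin{array}{c|c|c|c}
B(j+1,j,j)\La&B(j,j,j+1)\La&B(j+1,j+1,j)\La&B(j,j+1,j+1)\La\\ \hline
x&z&x,y&y,z
\end{array}
\]
In the same way $G_{j+1}\La$ corresponds to the whole digit. For $b\in\F_p$ put
\[
x_b=x-2by-b^2z,\qquad y_b=y+bz .
\]
The matrix $u(b)Wu(-b)$ has coordinates $(x_b,y_b,z)$. These are therefore the coordinates of $W_j(u(b)\La)$, up to a translation which depends only on $b$ and $G_j\La$. With $\beta=b_1-b_0\neq0$,
\begin{equation}\label{eq:change}
x_{b_1}=x_{b_0}-2\beta y_{b_0}-\beta^2z,\qquad y_{b_1}=y_{b_0}+\beta z .
\end{equation}

\subsection{Entropy}
All random variables in this subsection and in Section~\ref{sec:array} take finitely many values. We write $H$ for Shannon entropy, $I$ for mutual information and $\KL$ for relative entropy, all with natural logarithms. The total variation distance $\tv$ takes values in $[0,1]$. Besides the chain rules, we use three standard facts (see \cite{CT}).
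\begin{itemize}
\item Pinsker's inequality: $2\tv(\alpha,\alpha')^2\le\KL(\alpha\|\alpha')$.
\item For any fixed law $\alpha$, the quantity $I(X;Y)$ is at most the expected relative entropy, with respect to $\alpha$, of the law of $Y$ given $X$.
\item Two laws on $\F_p$ at distance $d$ have entropies differing by at most $d\log p+\log2$. This follows from Fano's inequality.
\end{itemize}

For a random $W\in\mathfrak{sl}_2(\F_p)$ define
\[
\Delta(W)=I(x_{b_1};y,z)+I(z;x_{b_0},y_{b_0})+I(z;x_{b_1},y_{b_1})+I(x_{b_1};x_{b_0},y_{b_0}).
\]
The translate of a law $\omega$ on $\F_p$ by $s$ is denoted by $\omega+s$. The next lemma is the only place where the field needs to be prime.

\begin{lemma}\label{lem:local}
Let $0<\theta\le1/20$, and let $\omega$ be the law of $x_{b_1}$. If $\Delta(W)\le\theta^4$ and $\tv(\omega+\beta,\omega)\le\theta$, then
\[
H(W)\ge3(1-2\theta)\log p-3 .
\]
\end{lemma}

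\begin{proof}
Put $X=x_{b_0}-2\beta y_{b_0}$ and $X'=-\beta^2z$, with laws $\alpha$ and $\alpha'$. By \eqref{eq:change}, $X+X'=x_{b_1}$. Any two of $X$, $X'$ and $X+X'$ have mutual information at most $\theta^4$, so their joint law is within $\theta^2$ of the product of their laws.

The law of $(X',X+X')$ is thus within $\theta^2$ of $\alpha'\otimes\omega$. It is also within $\theta^2$ of the law it would have if $X$ and $X'$ were independent. The same applies to $(X,X+X')$. Therefore
\[
\sum_s\alpha'(s)\,\tv(\alpha+s,\omega)\le2\theta^2,\qquad
\sum_s\alpha(s)\,\tv(\alpha'+s,\omega)\le2\theta^2 .
\]
By the first inequality, the set $P=\{s:\tv(\alpha+s,\omega)\le\theta\}$ satisfies $\alpha'(P)\ge1-2\theta$. By the second, some translate of $\alpha'$ is within $2\theta^2$ of $\omega$.

Let $\Sigma=\{s:\tv(\omega+s,\omega)\le2\theta\}$. Then $P-P\subseteq\Sigma$. If $s\in\Sigma+\Sigma$, then $\tv(\alpha'+s,\alpha')\le4\theta+4\theta^2$, so
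\[
\alpha'(P+s)\ge1-6\theta-4\theta^2>2\theta .
\]
Hence $P+s$ meets $P$, and $s\in P-P\subseteq\Sigma$. So $\Sigma$ is closed under addition. It contains $\beta$, and therefore $\Sigma=\F_p$. Averaging over translates shows that $\omega$ is within $2\theta$ of the uniform law, whence
\[
H(x_{b_1})\ge(1-2\theta)\log p-\log2 .
\]

Given $(x_{b_0},y_{b_0})$, each of $x_{b_1}$, $y_{b_1}$ and $z$ determines the other two. So both $H(y_{b_1})$ and $H(z)$ are at least $H(x_{b_1}\mid x_{b_0},y_{b_0})\ge H(x_{b_1})-\theta^4$. Finally,
\[
H(W)=H(x_{b_1})+H(y_{b_1})+H(z)-I(x_{b_1};y,z)-I(z;y_{b_1})\ge3H(x_{b_1})-4\theta^4 .\qedhere
\]
\end{proof}

\section{The array of entropies and its structure}\label{sec:array}

\subsection{Conditioning the walk}
Fix $\rho$, $M$ and $0<\eps<1$. Put $\ell=\log p$ and $\eta=2\log(4M)$.

\begin{convention}\label{conv}
Implied constants in this section depend only on $\rho$. We choose $\theta\le1/20$ small in terms of $\rho$ and $\eps$. We then choose $\gamma\le\theta$ small in terms of $\rho$ and $\theta$. Finally, $p$ is large in terms of all of these and $M$. Set
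\[
R=\lceil\ell/\gamma\rceil,\qquad r=\lceil\theta R\rceil,\qquad T=\lfloor\theta R^2\rfloor .
\]
Thus $\ell\le\gamma R$, and we may assume that $\eta\le\theta\ell$, $r\ge3$ and $T\ge10R$.
\end{convention}

For $n>T$, let $E_n$ be the event that
\[
\delta(\La_n)>\delta(\La_{n-1})\ge1\qquad\text{and}\qquad\delta(\La_m)<r\ \text{ for all }n-T\le m\le n .
\]
Most of this section is devoted to the following statement.

\begin{proposition}\label{prop:key}
Every $n>T$ satisfies $\PP(E_n)\le p^{-1+\eps}$.
\end{proposition}

Assume that this fails for some $n$, which is fixed from now on. Let $\QQ=\PP(\,\cdot\mid E_n)$ and
\[
L=-\log\PP(E_n)\le(1-\eps)\ell .
\]
All entropies below are taken under $\QQ$ unless stated otherwise. The \emph{past} at time $m$ is $\xi_{<m}=(\xi_0,\dots,\xi_{m-1})$, and it determines $\La_m$. Let $\kappa_m$ be the expected relative entropy, with respect to $\mu$, of the $\QQ$-law of $\xi_m$ given $\xi_{<m}$. By the chain rule, for $m<m'\le n$,
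\begin{equation}\label{eq:kappa}
\sum_{i<n}\kappa_i=L,\qquad
I(\xi_{<m};\,\xi_m,\dots,\xi_{m'-1})\le\kappa_m+\dots+\kappa_{m'-1}.
\end{equation}

The digits $\xi_m$ are no longer independent, but most of them still contain a fair coin. Call the past at time $m$ \emph{balanced} if $\QQ(\xi_m=b_i\mid\xi_{<m})\ge\rho$ for both $i=0,1$. Let $g_m$ be the $\QQ$-probability of this event. Pinsker's inequality gives
\begin{equation}\label{eq:balanced}
1-g_m\le\kappa_m/(2\rho^2).
\end{equation}
Using additional randomness, define $\sigma_m\in\{0,1,2,3\}$ as follows. If the past is not balanced, then $\sigma_m=3$. If it is balanced and $\xi_m=b_i$, then $\sigma_m=i$ with probability $\rho/\QQ(\xi_m=b_i\mid\xi_{<m})$. In all other cases $\sigma_m=2$. For $i=0,1$ this has the following effect:
\begin{equation}\label{eq:coin}
\begin{gathered}
\QQ(\sigma_m=i)=\rho g_m,\text{ and given }\sigma_m=i\text{ we have }\xi_m=b_i,\\
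\text{while }\xi_{<m}\text{ has its law conditioned on being balanced.}
\end{gathered}
\end{equation}
Put $S_m=(\xi_m,\sigma_m)$ for $m<n$, and let $S_n$ be constant.

\subsection{The local relations}
Let $n-T\le m\le n$ and $j\ge r$. On $E_n$ the digit $W_j(\La_m)$ is defined. We write $h_{m,j}$ and $i_{m,j}$ for the entropy and mutual information of its coordinates, always conditioned on $G_j\La_m$. A superscript $\bal$ means that $\QQ$ is further conditioned on the past at time $m$ being balanced. Such terms will be multiplied by $g_m$, and are omitted if $g_m=0$. Define
\begin{gather*}
H_m(j)=H(G_j\La_m),\qquad U_m(j)=h_{m,j}(x\mid y,z),\qquad Z_m(j)=h_{m,j}(z),\\
\lambda_m(j)=i_{m,j}(W;S_m)+i_{m,j}(W;S_{m-1}).
\end{gather*}
For $m<n$ define also
\begin{gather*}
\iota_m(j)=I(\xi_m;G_j\La_{m+1}),\qquad D_m(j)=g_m\,\Delta^{\bal}_{m,j},\\
I^+_m(j)=i_{m,j}(x_{\xi_m};y,z\mid S_m),\qquad I^-_m(j)=i_{m,j}(z;x_{\xi_m},y_{\xi_m}\mid S_m),
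\end{gather*}
where $\Delta^{\bal}_{m,j}$ is the sum defining $\Delta$ with $i^{\bal}_{m,j}$ in place of $I$.

All of these quantities are nonnegative, and $U_m(j),Z_m(j)\le\ell$. Conditioning further on $S_m$, or on $S_{m-1}$, lowers each of $U_m(j)$ and $Z_m(j)$ by at most $\lambda_m(j)$. The chain rule gives
\begin{equation}\label{eq:lambda}
\sum_{j\ge r}\lambda_m(j)\le H(S_m)+H(S_{m-1})\le\eta .
\end{equation}

All values of $\La_m$ have the same determinant. Two lattices with the same determinant and height lie in one $\SL_2(\cO)$-orbit, as one sees by mapping a reduced basis to a suitably scaled reduced basis. At most $r$ heights occur, so
\begin{equation}\label{eq:upper}
H_m(j)\le3j\ell+\log r\le4j\ell .
\end{equation}

\begin{lemma}\label{lem:relations}
For $n-T\le m<n$ and $j>r$,
\begin{align}
U_{m+1}(j-1)&\ge U_m(j)+I^+_m(j)-\lambda_m(j),\label{eq:in}\\
Z_{m+1}(j+1)&\le Z_m(j)-I^-_m(j)+\lambda_{m+1}(j+1),\label{eq:out}\\
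H_{m+1}(j)&\ge H_m(j)+\iota_m(j)+U_m(j)-Z_m(j-1)-\lambda_m(j)-\kappa_m,\label{eq:flux}
\end{align}
and
\begin{equation}\label{eq:reflect}
D_m(j)\le U_m(j)-Z_m(j)+\tfrac2\rho\big(I^+_m(j)+I^-_m(j)\big)+(1-g_m)\ell+\lambda_m(j).
\end{equation}
\end{lemma}

\begin{proof}
Write $\xi=\xi_m$, $S=S_m$, $h=h_{m,j}$, $i=i_{m,j}$ and $\widetilde\La=u(\xi)\La_m$. For a triple $\mathbf v$ put $\Phi(\mathbf v)=H(B(\mathbf v)\widetilde\La\mid S)$. Since $\La_{m+1}=a\widetilde\La$, equation \eqref{eq:conj} gives
\[
H(B(i_1,i_2,i_3)\La_{m+1}\mid S)=\Phi(i_1+1,i_2,i_3-1).
\]
All the groups below are contained in $G_r$, which acts freely on $G_r\widetilde\La$. Hence the orbits of $\widetilde\La$ under $B(\mathbf v)$ and $B(\mathbf w)$ together determine its orbit under their intersection $B(\max(\mathbf v,\mathbf w))$. Each of them determines its orbit under $B(\min(\mathbf v,\mathbf w))$. Here the maximum and the minimum are taken coordinatewise. By submodularity of entropy,
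\begin{equation}\label{eq:submod}
\Phi(\max(\mathbf v,\mathbf w))+\Phi(\min(\mathbf v,\mathbf w))\le\Phi(\mathbf v)+\Phi(\mathbf w).
\end{equation}

\medskip\noindent\emph{Relation} \eqref{eq:in}.
Conditioning on $S$, and then applying \eqref{eq:submod} to $(j+1,j,j-1)$ and $(j,j,j)$, gives
\begin{equation}\label{eq:chain}
\begin{aligned}
U_{m+1}(j-1)&\ge\Phi(j+1,j,j-1)-\Phi(j,j,j-1)\\
&\ge\Phi(j+1,j,j)-\Phi(j,j,j)=h(x_\xi\mid S)\\
&=h(x\mid y,z,S)+I^+_m(j)\ge U_m(j)-\lambda_m(j)+I^+_m(j).
\end{aligned}
\end{equation}

\medskip\noindent\emph{Relation} \eqref{eq:out}.
Similarly, applying \eqref{eq:submod} to $(j+2,j+1,j)$ and $(j+1,j+1,j+1)$ gives
\begin{align*}
Z_{m+1}(j+1)-\lambda_{m+1}(j+1)&\le\Phi(j+2,j+1,j+1)-\Phi(j+2,j+1,j)\\
&\le\Phi(j+1,j+1,j+1)-\Phi(j+1,j+1,j)\\
&=h(z\mid x_\xi,y_\xi,S)\le Z_m(j)-I^-_m(j).
\end{align*}

\medskip\noindent\emph{Relation} \eqref{eq:flux}.
We have $H_{m+1}(j)=\iota_m(j)+H(G_j\La_{m+1}\mid\xi)$, and \eqref{eq:kappa} gives $H(G_j\La_m\mid\xi)\ge H_m(j)-\kappa_m$. With $B=B(j,j,j-1)$, the difference $H(G_j\La_{m+1}\mid\xi)-H(G_j\La_m\mid\xi)$ equals
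\[
H\big(B(j+1,j,j-1)\widetilde\La\mid B\widetilde\La,\xi\big)-H\big(G_j\widetilde\La\mid B\widetilde\La,\xi\big).
\]
The first term can only decrease when $\xi$ is replaced by $S$. By \eqref{eq:chain} it is therefore at least $U_m(j)-\lambda_m(j)$. The second term is $h_{m,j-1}(z\mid x_\xi,y_\xi,\xi)\le Z_m(j-1)$.

\medskip\noindent\emph{Relation} \eqref{eq:reflect}.
Let $\Delta'$ be the sum of the first three terms of $\Delta^{\bal}_{m,j}$. By \eqref{eq:coin},
\[
\rho g_m\Delta'\le I^+_m(j)+I^-_m(j).
\]
By \eqref{eq:change}, the fourth term equals
\begin{align*}
h^{\bal}(x_{b_1})-h^{\bal}(z\mid x_{b_0},y_{b_0})
&=h^{\bal}(x\mid y,z)+i^{\bal}(x_{b_1};y,z)-h^{\bal}(z)+i^{\bal}(z;x_{b_0},y_{b_0})\\
&\le h^{\bal}(x\mid y,z)-h^{\bal}(z)+\Delta' .
\end{align*}
Whether the past is balanced is determined by $S$. Conditioning on this information gives
\[
g_mh^{\bal}(x\mid y,z)\le U_m(j),\qquad
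Z_m(j)\le g_mh^{\bal}(z)+(1-g_m)\ell+\lambda_m(j).
\]
Together these inequalities give \eqref{eq:reflect}.
\end{proof}

\begin{corollary}\label{cor:sum}
Let $n-T\le m_0<n$, and let $J$ be an interval of integers in $(r,5R]$. Then
\[
\sum_{m=m_0}^{n-1}\sum_{j\in J}\big(\iota_m(j)+D_m(j)\big)\le\sum_{j\in J}\big(H_n(j)-H_{m_0}(j)\big)+O(\theta R^2\ell).
\]
\end{corollary}

\begin{proof}
The rectangle of summation meets at most $2T$ diagonals of either family. Relation \eqref{eq:in} telescopes along the diagonals on which $m+j$ is constant, and \eqref{eq:out} along those on which $m-j$ is constant. By \eqref{eq:lambda}, the sums of $I^+$ and of $I^-$ over the rectangle are therefore each at most $2T\ell+T\eta=O(T\ell)$.

Relations \eqref{eq:flux} and \eqref{eq:reflect} give
\begin{align*}
\iota_m(j)+D_m(j)\le{}&H_{m+1}(j)-H_m(j)+Z_m(j-1)-Z_m(j)\\
&+\tfrac2\rho\big(I^+_m(j)+I^-_m(j)\big)+2\lambda_m(j)+(1-g_m)\ell+\kappa_m .
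\end{align*}
Sum this over the rectangle. The terms in $Z$ telescope in $j$ and contribute at most $T\ell$. The terms in $I^\pm$ and $\lambda$ contribute $O(T\ell)$. The last two terms contribute $O(R\ell^2)$, by \eqref{eq:kappa} and \eqref{eq:balanced}. Both $T\ell$ and $R\ell^2$ are at most $\theta R^2\ell$.
\end{proof}

\subsection{Most digits have almost full entropy}

\begin{lemma}\label{lem:full}
There is a time $n-T\le m<n$ such that every $R\le j\le2R$ satisfies
\[
H_m(j)\ge3j\ell-O(\theta R\ell).
\]
\end{lemma}

\begin{proof}
\emph{Choice of the time.} By Corollary~\ref{cor:sum} and \eqref{eq:upper},
\[
\sum_{m=n-T}^{n-1}\ \sum_{r<j\le5R}\big(\iota_m(j)+D_m(j)\big)=O(R^2\ell)=O(\gamma R^3).
\]
Since $\iota_m(j)$ is nondecreasing in $j$, it follows that $\sum_m\iota_m(4R+2)=O(\gamma R^2)$. Also $\sum_m\kappa_m\le\gamma R$. There are at least $\theta R^2/4$ times $m$ in $[n-T,n-2R-1]$. By Markov's inequality, one of them satisfies
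\begin{equation}\label{eq:time}
\begin{gathered}
\sum_{r<j\le2R}D_m(j)=O(\gamma R/\theta),\qquad
\sum_{i=0}^{2R}\iota_{m+i}(4R+2)=O(\gamma R/\theta),\\
\sum_{i=0}^{2R}\kappa_{m+i}=O(\gamma/\theta).
\end{gathered}
\end{equation}
Fix this $m$.

\medskip\noindent\emph{The next digits are forgotten.}
For $0\le i\le2R$ put $\zeta_i=\xi_{m+i}$ and $\Theta_i=\sum_{k\le i}\zeta_k\pi^k$. Let $\zeta=(\zeta_0,\dots,\zeta_{2R})$, and define
\[
Y=G_{2R+1}u(\Theta_{2R})\La_m,\qquad Y_i=G_{4R+2}\La_{m+i+1},\qquad V_i=G_{i+1}u(\zeta_i\pi^i)\La_m .
\]
By \eqref{eq:walk} we have $u(\Theta_i)\La_m=a^{-i-1}\La_{m+i+1}$, and $a^{-i-1}G_{4R+2}a^{i+1}\subseteq G_{2R+1}$. So $Y$ is a function of $Y_i$ and $\zeta_{>i}$. Using \eqref{eq:kappa} and \eqref{eq:time},
\begin{align*}
I(\zeta;Y)=\sum_iI(\zeta_i;Y\mid\zeta_{>i})
&\le\sum_i\big(I(\zeta_i;Y_i)+I(\zeta_i;\zeta_{>i}\mid Y_i)\big)\\
&\le\sum_i\big(\iota_{m+i}(4R+2)+I(\xi_{<m+i+1};\zeta_{>i})\big)=O(\gamma R/\theta).
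\end{align*}
On the other hand, $u(\Theta_{2R}-\Theta_i)\in G_{i+1}$, so $V_i$ is a function of $Y$ and $\zeta_{<i}$. Hence
\[
I(\zeta;Y)=\sum_iI(\zeta_i;Y\mid\zeta_{<i})\ge\sum_iI(\zeta_i;V_i\mid\zeta_{<i})\ge\sum_i\big(I(\zeta_i;V_i)-\kappa_{m+i}\big).
\]
It follows that $\sum_iI(\zeta_i;V_i)=O(\gamma R/\theta)$.

Put $\tau=\sqrt\gamma$. As $\gamma$ is small in terms of $\rho$ and $\theta$, every $0\le i\le2R$ satisfies $\kappa_{m+i}\le\tau$ and $g_{m+i}=1-O(\tau)\ge1/2$. For the same reason, all but $\theta R$ of the depths $j\in(r,2R]$ satisfy
\begin{equation}\label{eq:depth}
D_m(j)\le\tau\qquad\text{and}\qquad I(\zeta_j;V_j)\le\tau .
\end{equation}

\medskip\noindent\emph{The digit at such a depth.}
Let $j$ satisfy \eqref{eq:depth}, and let $\nu$ be the law of $G_{j+1}\La_m$. Let $b\in\{b_0,b_1\}$. The event $\zeta_j=b$ has probability at least $\rho/2$. Both $I(\zeta_j;V_j)$ and $I(\zeta_j;\La_m)$ are at most $\tau$. By Pinsker's inequality, conditioning on $\zeta_j=b$ changes the laws of $V_j$ and of $G_{j+1}\La_m$ by $O(\sqrt\tau)$. So $u(b\pi^j)\nu$ is within $O(\sqrt\tau)$ of the law of $V_j$. Comparing the two values of $b$ gives
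\[
\tv\big(u(\beta\pi^j)\nu,\nu\big)=O(\sqrt\tau).
\]
Since $g_m=1-O(\tau)$, the same holds for the law $\nu^{\bal}$ of $G_{j+1}\La_m$ given a balanced past.

The matrix $u(\beta\pi^j)$ preserves each $G_j$-orbit. On the digit at depth $j$ it adds $\beta$ to $x$ and fixes $y$ and $z$, so it adds $\beta$ to $x_{b_1}$. Let $\omega$ be the law of $x_{b_1}$ under $\nu^{\bal}$, conditioned on $G_j\La_m$. Then $\tv(\omega+\beta,\omega)$ has expectation $O(\sqrt\tau)$. Also $\Delta^{\bal}_{m,j}\le2\tau$.

By Markov's inequality, the conditional law of the digit satisfies the hypotheses of Lemma~\ref{lem:local} on a set of $G_j$-orbits of $\nu^{\bal}$-measure at least $1-\theta$. Therefore
\[
H_m(j+1)-H_m(j)=h_{m,j}(W)\ge g_mh^{\bal}_{m,j}(W)\ge3\ell-O(\theta\ell).
\]
Summing over the depths which satisfy \eqref{eq:depth} proves the lemma.
\end{proof}

\begin{corollary}\label{cor:final}
At the final time,
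\[
\sum_{r\le i<R}\big(\ell-Z_n(i)\big)=O(\theta R\ell).
\]
\end{corollary}

\begin{proof}
Apply Corollary~\ref{cor:sum} with $J=[R,2R]$, starting at the time given by Lemma~\ref{lem:full}. Its left hand side is nonnegative, so some $j\in J$ satisfies $H_n(j)\ge3j\ell-O(\theta R\ell)$. On the other hand, \eqref{eq:upper} and the chain rule give
\[
H_n(j)\le4r\ell+\sum_{r\le i<j}\big(2\ell+Z_n(i)\big)\le4r\ell+3j\ell-\sum_{r\le i<R}\big(\ell-Z_n(i)\big).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
So far the ascent at time $n$ has not been used. It leaves a trace along a whole diagonal of the array.

\begin{lemma}\label{lem:trace}
Every $r<j<R$ satisfies $U_{n-1-j}(j)\le L$.
\end{lemma}

\begin{proof}
Put $m=n-1-j$. Consider two outcomes in $E_n$ with the same orbit $G_j\La_m$ and the same digits $\xi_m,\dots,\xi_{n-1}$. Their lattices $u(\xi_m)\La_m$ differ by some $g\in G_j$. The upper right entry of $g$ is $w\pi^j$ modulo $\pi^{j+1}$, where $w$ is the difference between the two values of $x_{\xi_m}$ at depth $j$.

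By \eqref{eq:walk}, in both outcomes
\[
u(\xi_{n-1})\La_{n-1}=a^ju(\Theta)\,u(\xi_m)\La_m,\qquad\text{where }\Theta=\sum_{i=1}^j\xi_{m+i}\pi^i .
\]
So the two lattices $u(\xi_{n-1})\La_{n-1}$ differ by $g'=a^ju(\Theta)\,g\,u(-\Theta)a^{-j}$. Since $\Theta\in\pi\cO$, conjugation by $u(\Theta)$ does not change $g$ modulo $\pi^{j+1}$. Hence $g'\in\SL_2(\cO)$ and $g'\equiv u(w)$ modulo $\pi$. By Lemma~\ref{lem:step} both lattices have direction $(0:1)$. But $u(w)$ sends $(0:1)$ to $(w:1)$, so $w=0$.

Thus on $E_n$ the coordinate $x$ of $W_j(\La_m)$ is a function of $G_j\La_m$, $y$, $z$ and $\xi_m,\dots,\xi_{n-1}$. By \eqref{eq:kappa},
\[
U_m(j)=i_{m,j}(x;\xi_m,\dots,\xi_{n-1}\mid y,z)\le I(\xi_{<m};\xi_m,\dots,\xi_{n-1})\le L.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $r<j\le R/2-1$ and $m=n-1-j$. There are at least $R/4$ such $j$. Multiply \eqref{eq:reflect} by $\rho/2$ and use $D_m(j)\ge0$ and $Z_m(j)\le\ell$. Together with Lemma~\ref{lem:trace}, this gives
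\begin{align*}
Z_m(j)-I^-_m(j)&\le\big(1-\tfrac\rho2\big)\ell+\tfrac\rho2U_m(j)+I^+_m(j)+(1-g_m)\ell+\lambda_m(j)\\
&\le\ell-\tfrac12\rho\eps\ell+I^+_m(j)+(1-g_m)\ell+\lambda_m(j).
\end{align*}
Now apply \eqref{eq:out} $j+1$ times, along the diagonal from $(m,j)$ to $(n,2j+1)$. The result is
\begin{equation}\label{eq:ray}
\ell-Z_n(2j+1)\ge\tfrac12\rho\eps\ell-I^+_m(j)-(1-g_m)\ell-\sum_{i=0}^{j+1}\lambda_{m+i}(j+i).
\end{equation}
We sum \eqref{eq:ray} over $j$ and estimate the three error terms.
\begin{itemize}
\item The points $(n-1-j,j)$ lie on a single diagonal, along which \eqref{eq:in} telescopes. So the terms $I^+_m(j)$ add up to at most $\ell+R\eta$.
\item By \eqref{eq:kappa} and \eqref{eq:balanced}, the terms $(1-g_m)\ell$ add up to $O(\ell^2)$.
\item The points $(m+i,j+i)$ are distinct for distinct pairs $(j,i)$, and they involve at most $R$ times. By \eqref{eq:lambda}, the terms in $\lambda$ add up to at most $R\eta$.
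\end{itemize}
By Convention~\ref{conv}, each of these is $O(\theta R\ell)$. Therefore
\[
\sum_{r\le i<R}\big(\ell-Z_n(i)\big)\ge\tfrac18\rho\eps R\ell-O(\theta R\ell).
\]
As $\theta$ is small in terms of $\rho$ and $\eps$, this contradicts Corollary~\ref{cor:final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $C$ so that $C\ell^2>T+r$, and let $n\ge C\ell^2$. Suppose that $\delta(\La_n)\ge2$, and that the height is less than $r$ at all times in $[n-T-r,n]$. The last $r$ steps cannot all be descents. So the last ascent ends at some time $n'\in(n-r,n]$, at a height of at least $2$. Then $E_{n'}$ occurs. By Proposition~\ref{prop:key} and Lemma~\ref{lem:tail},
\[
\PP\big(\delta(\La_n)\ge2\big)\le rp^{-1+\eps}+(T+r+1)C_1e^{-c_1r}.
\]
Since $\gamma$ is small, $c_1r\ge c_1\theta\ell/\gamma\ge\ell$. Both $r$ and $T$ are bounded by $C\log^2p$. So for large $p$ the right hand side is at most $p^{-1+2\eps}$, and $\eps$ was arbitrary.
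\end{proof}

\section{Singularity of random matrices}\label{sec:application}

\subsection{Hankel and Toeplitz matrices modulo a prime}
The following classical fact links determinants to heights.

\begin{lemma}\label{lem:dictionary}
Let $\Theta=\sum_is_it^{-i}\in K$ and $d\ge1$. The matrix $(s_{i+j-1})_{i,j=1}^d$ is singular if and only if $\delta(a^{2d}u(\Theta)A^2)\ge2$.
\end{lemma}

\begin{proof}
The lattice consists of the vectors $(\pi^{-2d}(N'+N\Theta),N)$ with $N,N'\in A$, and its determinant has degree $2d$. So its height is at least $2$ if and only if some $(N',N)\ne(0,0)$ satisfies
\[
\deg N<d\qquad\text{and}\qquad\deg(N'+N\Theta)<-d .
\]
Such a pair has $N\ne0$. For a given $N$, a suitable $N'$ exists exactly when the coefficients of $t^{-1},\dots,t^{-d}$ in $N\Theta$ vanish. This says that the vector of coefficients of $N$ lies in the kernel of the matrix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modp} for $\cH_n$ and $\cT_n$]
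Take $t=\pi^{-1}$ and $\La_0=A^2$. By \eqref{eq:walk} and Lemma~\ref{lem:dictionary}, $\cH_n$ is singular if and only if $\delta(\La_{2n})\ge2$. If $c$ is small, then $p\le\exp(c\sqrt n)$ implies $2n\ge C\log^2p$, so Theorem~\ref{thm:main} applies. The matrix $\cT_n$ is $\cH_n$ with its columns in reverse order.
\end{proof}

\subsection{Symmetric Toeplitz matrices modulo a prime}
Here we use the freedom in the choice of $t$ and $\La_0$.

\begin{proof}[Proof of Theorem~\ref{thm:modp} for $\cS_n$]
We may assume that $p$ is odd and $n\ge2$. Let $s$ be a variable, put $f(s)=\sum_{|i|<n}\xi_{|i|}s^i$, and write $\CT$ for the constant term in $s$. Then $\cS_n$ is the Gram matrix of the form
\[
\langle v,v'\rangle=\CT\big(f(s)\,v(s)\,v'(s^{-1})\big)
\]
in the basis $s^{i-(n-1)/2}$, $0\le i<n$. The involution $s\mapsto s^{-1}$ preserves the form, so its two eigenspaces are orthogonal. Thus $\cS_n$ is singular if and only if the form is degenerate on one of them.

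Each eigenspace has a basis $w\cdot(s+s^{-1})^i$, $0\le i<d$. Here $w$ is $1$ or $s-s^{-1}$ if $n$ is odd, and $w=s^{1/2}\pm s^{-1/2}$ if $n$ is even. In each case $w^2=P(s+s^{-1})$ for a polynomial $P$ of degree at most $2$, and $2d=n+1-\deg P$.

Take $t=\pi^{-1}+\pi$. The identity
\[
\frac1{t-s-s^{-1}}=\frac1{\pi^{-1}-\pi}\sum_{i\in\mathbb Z}\pi^{|i|}s^i
\]
gives
\[
\sum_{k\ge0}\CT\big(f(s)(s+s^{-1})^k\big)\,t^{-k-1}=\frac{2\Theta}{\pi^{-1}-\pi},
\qquad\text{where }\Theta=\frac{\xi_0}2+\sum_{i=1}^{n-1}\xi_i\pi^i .
\]
Put $\varphi=2P(t)/(\pi^{-1}-\pi)$, so that $\deg\varphi=\deg P-1=n-2d$. Up to sign, the Gram matrix on the eigenspace is the matrix which Lemma~\ref{lem:dictionary} attaches to $\varphi\Theta$. Moreover,
\[
a^{2d}u(\varphi\Theta)A^2=\diag(\pi^{n-2d}\varphi,1)\;a^nu(\Theta)\;\diag(\varphi^{-1},1)A^2 .
\]
The first factor on the right lies in $\GL_2(\cO)$ and does not affect the height. The lattice $\La=\diag(\varphi^{-1},1)A^2$ has height at most $1$.

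Condition on $\xi_0$. Then $a^nu(\Theta)\La$ is the position after $n-1$ steps of the walk with digits $\xi_1,\dots,\xi_{n-1}$, started at $a\,u(\xi_0/2)\La$. This starting point has height at most $2$. Applying Theorem~\ref{thm:main} with $\eps/2$ to both eigenspaces gives the bound $2p^{-1+\eps/2}$, which is at most $p^{-1+\eps}$ for large $p$.
\end{proof}

\subsection{Characteristic zero}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $M$ be the size of the support of $\mu$. Choose two distinct points $b_0,b_1$ of the support, and let $2\rho$ be the smaller of their masses. Let $\mathcal R$ be the subring of $\mathbb C$ generated by the support and $(b_1-b_0)^{-1}$.

By the Nullstellensatz, $\mathcal R$ admits a homomorphism to a number field. Its image is finitely generated, so it is integral at all but finitely many primes of this field. By the prime ideal theorem, for every large $X$ the field has a prime of degree one with norm in $[X/2,X]$. Hence for every large $X$ there are a prime $p\in[X/2,X]$ and a ring homomorphism $\mathcal R\to\F_p$. The image of $\mu$ is $(\rho,M)$-admissible, since $b_1-b_0$ is a unit of $\mathcal R$.

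A singular matrix over $\mathcal R$ has a singular image over $\F_p$. Apply Theorem~\ref{thm:modp} with $\eps=1/2$ and $X=\exp(c\sqrt n)$. The singularity probability is at most $p^{-1/2}\le\sqrt2\exp(-c\sqrt n/2)$, which is at most $\exp(-c\sqrt n/3)$ for large $n$.
\end{proof}

In particular, the zeros in the number wall of a random sequence stay very close to its edge.

\begin{corollary}
Let $\mu$ be as in Theorem~\ref{thm:zero}. There is $C$ such that, almost surely,
\[
\det(\xi_{k+i+j-1})_{i,j=1}^n\ne0
\]
for all but finitely many pairs $(n,k)$ with $k\ge0$ and $n\ge C\log^2(k+2)$.
\end{corollary}

\begin{proof}
For each $n$ there are at most $\exp(\sqrt{n/C})$ values of $k$ to consider. If $C$ is large, the claim follows from Theorem~\ref{thm:zero} and the Borel--Cantelli lemma.
\end{proof}

\begin{remark}\label{rem:limit}
To exclude an event of probability $e^{-L}$, the proof needs $\log p>L$. It also needs depths much larger than $L$, because such an event may prescribe a number of final digits proportional to $L$. Filling these depths requires entropy of order at least $L^2$, while $n$ steps of the walk supply only $O(n)$. So this argument cannot go beyond $L$ of order $\sqrt n$, and it leaves open whether the singularity probability is exponentially small.
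\end{remark}

\end{document}
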